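# A Subpolynomial Approximation for Independent Set in String Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a set of weighted, connected polygonal objects in the plane, with $n$ vertices in total. The objects may have any shape and may cross each other any number of times, so every string graph arises as the intersection graph of such a set. Adamaszek, Har-Peled and Wiese (JACM 2019) gave a quasi-polynomial-time approximation scheme for Maximum Weight Independent Set in this setting, but the best published ratio in polynomial time is $n^{\varepsilon}$. We give a randomized polynomial-time algorithm with approximation ratio
$$2^{O(\sqrt{\log n}\,\log\log n)}=n^{o(1)}.$$
The same ratio follows for three more problems on these graphs:

- Coloring;
- packing pairwise non-adjacent induced copies of a fixed connected graph, which includes Induced Matching;
- finding a heaviest set of nodes at pairwise distance at least $d$, for any even $d$.

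The algorithm uses separators made of $O(\sqrt{\log n})$ curves, each specified by only $O(\sqrt{\log n})$ bits.

## 1 Introduction

Separators are the standard tool for hard problems on graphs that come from the plane. The Planar Separator Theorem of Lipton and Tarjan [11] gives both subexponential algorithms and approximation schemes for Maximum Independent Set in planar graphs. Geometric intersection graphs can be dense, so they need separators of a different kind. De Berg et al. [3] used separators consisting of few cliques for fat objects. De Berg, Kisfaludi-Bak, Monemizadeh and Theocharous [4] found such separators for several classes of non-fat objects, including map graphs, pseudo-disks and geodesic disks.

These classes all consist of *string graphs*, the intersection graphs of arbitrary connected sets in the plane. As observed in [4], clique-based separators cannot cover this whole class, because it contains all complete bipartite graphs.

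Adamaszek, Har-Peled and Wiese [1] avoid this obstacle by separating the unknown optimal solution instead of the graph. A set of disjoint objects can be split evenly by a closed curve with few pieces that meets few of the objects. Each piece is determined by a constant number of input objects, so the curve can be guessed. This gives a quasi-polynomial-time approximation scheme. Marx and Pilipczuk [12] turned the idea into exact parameterized algorithms, and Bonnet and Chang [5] recently gave a quasi-polynomial-time scheme that needs no geometric representation.

Much less is known in polynomial time. There is an approximation scheme for unweighted pseudo-disks [6], and there are constant-factor algorithms for unweighted axis-parallel rectangles [10, 13]. For line segments, Agarwal and Mustafa [2] obtained the ratio $\mathrm{OPT}^{1/2+o(1)}$. Fox and Pach [9] obtained $n^{\varepsilon}$ for curves any two of which cross a bounded number of times. Guessing separators also stops at $n^{\varepsilon}$. Each piece costs $\Theta(\log n)$ bits, so only a constant number of pieces is affordable, and then a constant fraction of the solution is lost at each of the $\Theta(\log n)$ levels of the recursion.

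The goal of this paper is to pass the $n^{\varepsilon}$ barrier without any restriction on the objects. An *object* is a connected union of closed polygons and line segments. Equivalently, the input may be a planar graph together with a list of connected subgraphs, where two subgraphs intersect if they share a node.

**Our result.**

> **Theorem 1.** There is a randomized polynomial-time algorithm that, given a set of weighted objects with $n$ vertices in total, computes a subset of pairwise disjoint objects. With probability at least $1-1/n$, its weight is within a factor $2^{O(\sqrt{\log n}\log\log n)}$ of the optimum.

The exponent of the running time is an absolute constant. Neither the complexity of a single object nor the number of crossings between two objects has to be bounded.

**Our approach.** Let $m\approx\sqrt{\log n}$. We build separators with $O(m)$ pieces from a random *pool* of $2^{O(m)}$ input objects, so that there are only polynomially many separators. The pool will usually contain no object of the optimal solution, but it may contain objects that can stand in for them.

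Section 2 states what such stand-ins must do. Section 3 supplies a dichotomy: either the pool contains them, or a good part of the solution lies in a set of objects that is $2^m$ times smaller than the current one. In the second case we restart on the smaller set, which can happen only $O(m)$ times.

Each restart adds constraints, and recording all of them would take too many bits. Section 4 shows that they can be summarized by two *ribbons*, each determined by two curves. This is the main topological step, since a curve may return to the same place many times. Section 5 puts the algorithm together.

The separators of Section 2 adapt the cuts of [1] and the boundary control of [12], and they use the sampling method of Clarkson and Shor [8]. Alternating between a few exactly specified subproblems and many coarsely specified ones is an idea of Chuzhoy and Ene [7]. They used it for axis-parallel rectangles, with a grid where we use a pool.

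**Applications.** A connected union of objects is again an object. Theorem 1 therefore also applies to problems whose natural objects are complicated even when the input consists of segments. Section 6 gives examples.

## 2 Separators made of strings and walls

**Normalizing the input.** Overlay the objects and triangulate the result. Each object becomes a connected subgraph of a plane straight-line graph, and two objects intersect exactly when their subgraphs share a vertex. Replace each subgraph by a simple polygonal curve that runs closely around a spanning tree and passes through each of its vertices. We call these curves *strings*.

After a perturbation that keeps the intersection graph, no edge is vertical, strings cross transversally, and all vertices and crossings have distinct $x$-coordinates. We subdivide the first edge of each string so that it meets no other string, and call this edge the string's *marker*. We enclose everything in a triangle, the *frame*, also in general position.

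The input size grows only polynomially. From now on $n$ is the number of vertices and crossings, and we assume that it exceeds a suitable constant. Discard the strings of weight less than $1/n$ times the maximum, and group the others by powers of two. Treating each group separately costs a factor $O(\log n)$, so we may ignore the weights.

The vertical lines through the vertices and crossings cut the plane into *slabs*. In each slab we fix three vertical *standard lines*. A vertical segment can be slid within its slab, with its endpoints adjusted, without changing the set of strings it meets. There are thus only $n^{O(1)}$ combinatorially different segments on standard lines.

**Walls and junctions.** A *site* is a string or a marker. Let $S$ be a set of pairwise disjoint sites. Its *free space* is the interior of the frame minus the sites. The middle standard lines meet the free space in open segments, the *walls* of $S$. The walls cut the free space into cells. At most one vertex lies between two consecutive middle lines, so each cell is bounded by at most three walls.

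Take the graph with a node for each cell and an edge for each wall. It is connected and has $|S|$ independent cycles. Repeatedly delete its nodes of degree one. We call the remaining walls *essential*, and the remaining nodes of degree three *junctions*. There are at most $2|S|$ junctions.

A wall is inessential exactly when both its ends lie on the same site, or both on the frame, and it cuts off a part of the free space with no other site inside. Hence a junction of $S$ is already a junction of at most nine sites of $S$: at most three that bound it, and at most two per wall to keep that wall essential. Nine sites have only $O(1)$ junctions, which gives the following.

**Observation 2.** *Each wall of a junction is specified by at most nine sites, its* definers, *and $O(1)$ further bits. It is an essential wall of every set of disjoint sites that contains its definers and does not meet it.*

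**Regions.** A *region with $k$ borders* is specified by $k$ sites and junction walls, its *borders*. It is a union of connected components of the complement of the borders inside the frame. We impose two requirements:

- The border sites and the definers of the border walls are pairwise disjoint, meet no border wall, and lie outside the region.
- Every site on which a border wall ends is a border.

The complement of the borders has $O(k)$ components. So there are $s^{O(k)}$ regions with at most $k$ borders whose sites and definers come from a given set of $s\geq2$ sites.

**Proxies.** Let $F$ be a set of disjoint strings in a region $R$, and put $c_0=2000$. A probability distribution $\nu$ on the strings contained in $R$ is a *$K$-proxy for $F$* if it has the following properties.

- **(P1)** Two independent samples are distinct and intersect with probability at most $1/(10K^2)$.
- **(P2)** Every string in the support meets at most $|F|/K$ strings of $F$.
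- **(P3)** If an open segment $s\subseteq R$ on a standard line meets $\delta|F|$ strings of $F$, then a sample meets $s$ with probability at least $\delta/c_0-1/K$.

If $|F|\geq K$, the uniform distribution on $F$ is a $K$-proxy.

**Lemma 3.** *Let $R$ be a region with at most $k$ borders, and let $K\geq k$ exceed a suitable constant. Let $F$ be a set of at least $K$ disjoint strings in $R$, with a $K$-proxy $\nu$, and let $Y$ be any set of strings in $R$. Then $R$ contains two disjoint regions that together contain all but $O(|F|\log K/\sqrt K)$ strings of $F$. We may require either one of the following:*

1. *each region has at most $k+O(\sqrt K)$ borders and contains at most $3|Y|/4$ strings of $Y$;*
2. *each region has at most $2k/3+O(\sqrt K)$ borders.*

*Every site or definer of the two regions is one of $R$, a string in the support of $\nu$, or the marker of a string in $Y$.*

*Proof.* Draw $K$ strings from $\nu$. If $Y\neq\emptyset$, also draw $K$ uniformly random strings from $Y$. Let $S$ consist of the border sites and definers of $R$, the strings drawn from $\nu$, and the markers of the strings drawn from $Y$. We omit a marker if its string was also drawn from $\nu$. By (P1), the sites in $S$ are pairwise disjoint with probability at least $0.9$.

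Cut the free space of $S$ along the junction walls of $S$ and the border walls of $R$. The latter are essential by Observation 2. So each resulting *face* is bounded by at most three walls and three sites.

Every junction wall and every face is specified by $O(1)$ draws or old sites and walls, plus $O(1)$ bits. There are $K^{O(1)}$ ways to choose these, and the remaining draws are independent of the chosen ones. No site meets a wall or a face. A union bound therefore shows that both of the following hold with probability at least $0.9$:

- every junction wall is met by a sample from $\nu$ with probability $O(\log K/K)$;
- every face contains the starting points of at most an $O(\log K/K)$ fraction of $Y$.

Fix an outcome with these properties and with disjoint sites. Each junction wall lies inside $R$ or is disjoint from $R$. By (P3), it meets $O(|F|\log K/K)$ strings of $F$. By (P2), each site meets at most $|F|/K$ of them.

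Let $H$ be the incidence graph of the sites, the walls just used, and the faces. It is planar and has $O(K)$ nodes. For the first option, give each node one unit of weight for every starting point of a string of $Y$ that it contains. For the second option, give weight one to each border of $R$. The Planar Separator Theorem [11] partitions the nodes into $A_1,Z,A_2$ such that $|Z|=O(\sqrt K)$, no edge joins $A_1$ to $A_2$, and each $A_i$ has at most two thirds of the weight.

As *new borders*, take the sites and walls that belong to $Z$ or bound a face in $Z$. Add the definers of these walls and the sites on which they end. There are $O(\sqrt K)$ new borders, so they meet $O(|F|\log K/\sqrt K)$ strings of $F$.

Remove the new borders from $R$. Let $R_1$ be the remaining part that lies in nodes of $A_1$ or faces of $Z$, and let $R_2$ be the part that lies in nodes of $A_2$. Each $R_i$ is a region whose borders are the old and new borders touching it. An old border that touches $R_i$ and is not new belongs to $A_i$, which gives the bounds on the borders. Under the first option, $R_i$ contains at most a fraction $2/3+O(\log K/\sqrt K)\leq3/4$ of $Y$. ∎

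From now on $m=\lceil\sqrt{\log_2 n}\,\rceil$. We need two consequences of Lemma 3 in which $F$ serves as its own proxy.

**Corollary 4.** *There are constants $k_0$ and $c$ with the following property. Let $F$ be a set of at least $m^c$ disjoint strings in a region $R$.*

1. *If $R$ has at most $m^5$ borders, then it contains a region with at most $k_0$ borders that contains $|F|/m^{O(1)}$ strings of $F$.*
2. *If $R$ has at most $m^2$ borders, then it contains pairwise disjoint regions with at most $m^4$ borders each, which together contain at least $(1-1/m)|F|$ strings of $F$. Each of them contains between $|F|/m^{O(1)}$ and $|F|/m^7$ of these strings.*

*Proof.* For part 1, apply the second option with $K=k$ while the number $k$ of borders exceeds a large constant $k_0$. Keep the region containing more strings. Each round reduces $k$ to at most $3k/4$ and keeps at least a quarter of the strings, and there are $O(\log m)$ rounds.

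For part 2, apply the first option recursively, with $K=m^4$ and with $Y$ the set of strings of $F$ in the current region. Stop at regions containing at most $|F|/m^7$ strings. The depth is $O(\log m)$. So each region has $O(m^2\log m)$ borders, and we lose an $O(\log^2m/m^2)$ fraction of $F$. There are $m^{O(1)}$ regions. Dropping those with fewer than $|F|/m^{c'}$ strings, for a large constant $c'$, loses at most another $1/(2m)$ fraction. ∎

## 3 Strings that can serve as proxies

The difficult requirement is (P3): the proxies must reach every segment that many solution strings reach. This section shows that, against any distribution on segments, it suffices to meet two well-chosen segments and avoid two well-chosen strings. We start with a topological fact.

**Lemma 5.** *Let $c$ and $d$ be disjoint simple curves. Consider $t\geq10$ disjoint curves, each joining an interior point of $c$ to an interior point of $d$ and otherwise avoiding $c\cup d$. Then at least $t/5$ of them lie in a* band. *This is a closed disk bounded by two of the curves, a subcurve of $c$ and a subcurve of $d$, whose interior avoids $c\cup d$.*

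*Proof.* Slitting the sphere along $c$ and $d$ gives an annulus. The curves cut it into $t$ cyclically arranged disks. Delete the disk containing the point at infinity, and the at most four disks that have an endpoint of $c$ or $d$ on their boundary. The others form at most five chains, and the longest chain is the band. ∎

Let $\xi$ be a distribution on open segments of standard lines. For a string $z$, write $\xi(z)$ for the probability that a sample meets $z$.

**Lemma 6.** *Let $F$ be a set of disjoint strings, let $\xi$ have rational probabilities, and let $\delta>0$ be the average of $\xi(z)$ over $z\in F$. Assume that $\delta^4|F|$ exceeds a suitable constant. Then there are strings $u,v\in F$ and vertical segments $c,d$ from $u$ to $v$, each contained in a segment of the support of $\xi$, such that:*

1. *$\Omega(\delta^4|F|)$ strings of $F\setminus\{u,v\}$ meet both $c$ and $d$;*
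2. *every string $z$ that avoids $u\cup v$ and meets both $c$ and $d$ satisfies $\xi(z)\geq\delta/c_0$.*

*Proof.* By sliding copies within their slabs, we may assume that $\xi$ is uniform on a large number $M$ of segments lying on distinct vertical lines. At least $\delta|F|/2$ strings of $F$ meet at least $\delta M/2$ segments each.

Let $z$ be such a string, and suppose it meets $M_z$ segments. Call a pair of these segments *near* if some subcurve of $z$ joining them meets fewer than $M_z/100$ segments. Call the pair *far* otherwise.

Sample each of the $M_z$ segments with probability $\pi=100/M_z$. The pairs of sampled segments that are consecutive somewhere along $z$ form a planar graph, as we see by contracting the segments. Its expected number of edges is at most $3\pi M_z$. A near pair becomes an edge with probability at least $\pi^2/4$. So there are at most $12M_z/\pi=0.12M_z^2$ near pairs, and at least $M_z^2/4$ far pairs.

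By averaging, one pair of segments is far for $\Omega(\delta^3|F|)$ strings. From each of these strings take a minimal subcurve joining the pair. Lemma 5 gives a band containing $\Omega(\delta^3|F|)$ of the subcurves, linearly ordered. Each of them meets at least $\delta M/200$ segments. Split them into $L=\lceil3200/\delta\rceil$ consecutive runs of nearly equal size.

Consider any one of the $M$ segments. Each component of its intersection with the band meets an interval of subcurves. This interval is a prefix or a suffix, unless the component is the whole segment. So at most two components account for all the subcurves that the segment meets. Apart from at most four runs, every run that the segment meets is therefore crossed completely by one component.

Summing over the runs, there are at least $L\delta M/200-4M\geq L\delta M/400$ complete crossings. Hence one run is completely crossed by at least $\delta M/400$ segments. Let $u$ and $v$ be its outermost strings, and let $T$ be the part of the band between their subcurves. Each of these segments contains a cross-cut of $T$ from $u$ to $v$. The cross-cuts are disjoint and so linearly ordered. Let $c$ and $d$ be those one third and two thirds of the way along.

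All strings of the run meet $c$ and $d$, which proves part 1. For part 2, consider a curve from $c$ to $d$ that avoids $u\cup v$. If it stays in $T$, it meets every cross-cut between $c$ and $d$. Otherwise it leaves $T$ through an end, and then it meets every cross-cut before $c$ or every cross-cut after $d$. In either case it meets about $\delta M/1200$ segments or more. Finally, slide $c$ and $d$ back to their standard lines. ∎

## 4 Ribbons

The algorithm will repeatedly restrict itself to the strings that meet some further segment. We need one constraint of constant description size that implies all these restrictions and still holds for many solution strings. A band would be the natural candidate, but the strings may come back and run through its ends. We therefore allow the band to overlap itself.

A *ribbon* is a locally injective piecewise-linear map $\phi$ from a square into the plane with the following properties:

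- The top and bottom edges map onto subcurves $p$ and $q$ of two strings. These are the *sides* of the ribbon.
- The left and right edges map onto segments $a$ and $b$ of two different standard lines.
- The curve $\Pi=p\cup b\cup q$ is simple.

Thus the sides may cross $a$ many times, but they do not cross $b$. The *inner side* of $b$ is the side on which the square lies. A *passage* is the image of a path from the left edge to the right edge, through the interior of the square, such that the image meets $\Pi$ only in its last point.

For a point off $\Pi\cup a$, let $\omega$ be its number of preimages. This is the absolute value of the winding number of the closed curve $\Pi\cup a$ around the point. A passage is *exposed* if $\omega=0$ just behind its first point, on the other side of $a$.

A string *escapes* the ribbon if it has a subcurve that starts on the inner side of $b$, avoids $\Pi$ afterwards, and ends at a point with $\omega=0$. This can be tested in polynomial time given only $p$, $q$ and the inner side, for which there are $n^{O(1)}$ choices.

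A string that contains an exposed passage escapes. Conversely, an escaping subcurve can be lifted to the square, starting from the right edge. The lift must reach the left edge before the subcurve ends, so the string contains a passage.

A ribbon is *valid* for a region $R$ if the strings containing its sides are disjoint from $R$ and every passage contained in $R$ is exposed. In that case, a string in $R$ escapes if and only if it contains a passage. We also allow an *empty ribbon*. It is always valid, and every string counts as escaping it and as containing a passage of it.

**Lemma 7.** *Let $\rho$ be a ribbon valid for $R$. Let $F$ be a set of disjoint strings in $R$, each containing a passage of $\rho$, with $|F|$ larger than a suitable constant. Let $c\subseteq R$ be a segment of a standard line that is crossed by every string in $F$. Then there is a ribbon $\rho'$ with sides on two strings $u,v\in F$ such that:*

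1. *at least $|F|/50$ strings of $F\setminus\{u,v\}$ contain a passage of $\rho'$;*
2. *every passage of $\rho'$ contained in $R$ is exposed;*
3. *every string in $R$ that contains a passage of $\rho'$ meets $c$ and contains a passage of $\rho$.*

*Proof.* Suppose first that $\rho$ is empty. Choose for each string of $F$ one edge crossing $c$. Let $\rho'$ be the trapezoid bounded by the two outermost chosen edges and two standard lines in the slab of $c$. This ribbon has all three properties.

Now assume that $\rho$ is not empty. Slide $c$ to a standard line that contains neither $a$ nor $b$. Then $c$ misses $\Pi\cup a$.

*The core.* Let $D$ be the set of interior points of the square that can be joined to the right edge by a path whose image meets $\Pi$ only at its end. We call $D$ the *core*, and we claim that $\phi$ is injective on it.

The complement of $\Pi$ in the sphere is an open disk, and the components of $a\setminus\Pi$ are disjoint chords of this disk. They cut it into simply connected faces whose adjacency graph is a tree. The map $\phi$ is a local homeomorphism and sends the boundary of the square into $\Pi\cup a$. Hence $D$ consists of homeomorphic copies of faces, glued along copies of chords, and each copy of a face has at most one neighbour across each chord. A locally injective map from a connected graph to a tree is injective. This proves the claim and also shows that $D$ is a disk.

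We identify $D$ with its image. Its boundary consists of the inner side of $b$, chords coming from the left edge, parts of $p$ and $q$, and possibly the outer side of $b$. The passages are exactly the curves through $D$ from one of those chords to the inner side of $b$.

*Choosing subcurves.* For $z\in F$, let $h_z$ be a minimal subcurve of $z$ that contains a passage and a point of $c$. There are two possibilities:

- $h_z$ is a passage $s_z$ that meets $c$.
- $h_z$ consists of a passage $s_z$ that misses $c$, followed by a *tail*. The tail meets $c$ only in its last point and contains no passage.

The tail can be attached at either end of $s_z$, so there are three types. Keep only the strings of the most frequent type.

Their passages $s_z$ are disjoint and cut $D$ into a sequence of *lanes*. The outer side of $b$ touches at most one lane. If there are tails, then $c$ also meets at most one lane. Keep a third of the strings, consecutive in this order, such that no lane between them is one of these exceptional lanes.

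*The type without tails.* Here $c$ lies in $D$. Let $u$ and $v$ be the first and last kept strings. Let $\rho'$ be the restriction of $\phi$ to the part of the square between $s_u$ and $s_v$. The other kept strings contain passages of $\rho'$.

A passage of $\rho'$ contained in $R$ avoids $p\cup q$. Traced back from $b$, it cannot reach the outer side of $b$ either, so it stays in $D$. It is therefore a passage of $\rho$. It is exposed for $\rho'$ because restricting $\phi$ does not increase $\omega$. It meets $c$ because $c$ joins $s_u$ to $s_v$ inside $D$.

*The types with tails.* Call the edge of the square at which the curves $h_z$ start the *entry*, and the opposite edge the *exit*. Consider a lane between two consecutive kept strings. The tails meet it in disjoint curves. Since no tail contains a passage, each of these curves has both ends on the left edge or both ends on the right edge. So they do not separate the two passages that bound the lane.

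Consequently there is a simple curve $\mu$ in $D$ that crosses every kept $s_z$ once and avoids $c$ and all kept tails. Apply Lemma 5 to the parts of the curves $h_z$ from $\mu$ to $c$. We obtain a band $T$ whose outermost curves lie on two strings $u$ and $v$. Shorten $\mu$ to its part between $s_u$ and $s_v$.

Let $Q$ be the part of the square enclosed by the entry, $s_u$, $\mu$ and $s_v$. Glue $Q$ to $T$ along $\mu$. The two lie on opposite sides of $\mu$, so the resulting map is locally injective. It is a ribbon $\rho'$ with sides $h_u$ and $h_v$, whose left edge is part of the entry and whose right edge lies on $c$. For every other string $z$ in the band, $h_z$ is a passage of $\rho'$. There are at least $|F|/45-O(1)$ such strings, which proves part 1.

Let $\gamma$ be a passage of $\rho'$ contained in $R$. It ends on $c$. The curve $\mu$ lies in the cores of both ribbons. By injectivity on the core, whenever $\gamma$ crosses $\mu$ in the plane, it also does so in the square of $\rho'$.

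The initial part of $\gamma$, up to its first point on $\mu$, runs in $Q$. Traced back from $\mu$, it stays in $D$, since it avoids $p\cup q$ and cannot reach the outer side of $b$. So $\gamma$ starts on the entry, in one of the lanes between $s_u$ and $s_v$.

As long as $\gamma$ stays in these lanes, it lies in $Q$ for both ribbons or for neither. Hence it cannot return to the entry. It must leave the lanes in order to reach $c$, and it can do so only through the exit. So an initial part of $\gamma$ is a passage of $\rho$, which proves part 3.

Finally, let $x$ be a point just behind the first point of $\gamma$. The initial part of $\gamma$ reaches $\mu$ from the side opposite to $T$, without meeting the boundary of $T$ earlier. Hence $x\notin T$. It remains to see that $x$ has no preimage in $Q$.

- If the entry is the left edge, this holds because $\gamma$ begins with a passage of $\rho$, which is exposed.
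- If the entry is the right edge, then the interior of $Q$ lies in $D$, because $D$ is a disk. The point $x$ lies at the outer side of $b$, which touches none of our lanes.

Thus $\omega=0$ at $x$ for $\rho'$, which proves part 2. ∎

## 5 The algorithm

The algorithm lists the subproblems that it specifies exactly, draws a pool for each of them, and solves a dynamic program. We describe these three steps and then analyse them.

**Step 1: Listing the base states.** A *base state* $\sigma$ consists of a region with at most $k_0$ borders and two ribbons. Each ribbon is empty or is given by its sides and its inner side. Let $X_\sigma$ be the set of strings in the region that escape both ribbons. There are $n^{O(1)}$ base states.

We call $\sigma$ *valid* if both its ribbons are valid for its region. The algorithm lists all choices of the data and does not check validity.

**Step 2: Drawing the pools.** For each $\sigma$ with $X_\sigma\neq\emptyset$, draw $2^mm^8$ strings from $X_\sigma$, uniformly and independently. They form the *pool* of $\sigma$.

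A *test set* of $\sigma$ consists of the strings of $X_\sigma$ that lie in a given region with at most $m^5$ borders and meet each of at most two given segments on standard lines. Over all base states there are $2^{O(m^7)}$ test sets. A test set with more than $|X_\sigma|/2^m$ elements misses the pool with probability at most $e^{-m^8}$. So with probability at least $1-1/n$ we have, for all $\sigma$:

$$\text{every test set of }\sigma\text{ that misses the pool has at most }|X_\sigma|/2^m\text{ elements.}\tag{$*$}$$

We assume $(*)$ from now on.

**Step 3: Filling the table.** Let $k_1$ be a large constant. For a base state $\sigma$, consider all regions $R$ with at most $k_1m$ borders whose sites and definers are pool strings, markers of pool strings, or sites and definers of the region of $\sigma$. There are $(2^{O(m)})^{O(m)}=n^{O(1)}$ such regions. Write $X_\sigma[R]$ for the set of strings of $X_\sigma$ contained in $R$, and let $\mathcal X$ be the family of all sets $X_\sigma[R]$.

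Process the sets $X\in\mathcal X$ in order of increasing size. Store for $X$ the largest of the following sets of disjoint strings:

- a single string of $X$, if there is one;
- the set stored for some $X'\subsetneq X$;
- the union of the sets stored for $X',X''\subsetneq X$, where no string of $X'$ meets a string of $X''$.

Let $\mathrm{val}(X)$ be the size of the stored set. All this takes polynomial time. The output is the set stored for the set of all strings. That set equals $X_\sigma$ when $\sigma$ consists of the whole interior of the frame and two empty ribbons.

**Analysis.** The next lemma is the dichotomy announced in the introduction.

**Lemma 8.** *There is a constant $c_1$ with the following property. Let $\sigma$ be a valid base state, and let $R$ be a region with at most $k_1m$ borders contained in the region of $\sigma$. Let $F\subseteq X_\sigma[R]$ be a set of at least $m^{c_1}$ disjoint strings. Then one of the following holds.*

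- **(a)** *Some $F^*\subseteq F$ with $|F^*|\geq(1-1/m)|F|$ has an $m^2$-proxy supported on the pool strings in $R$.*
- **(b)** *Some valid base state $\sigma'$ satisfies $X_{\sigma'}\subseteq X_\sigma[R]$ and $|X_{\sigma'}|\leq|X_\sigma|/2^m$, and $X_{\sigma'}$ contains at least $|F|/m^{c_1}$ strings of $F$.*

*Proof.* Take the regions given by part 2 of Corollary 4. For such a region $U$, let $F_U$ be the set of strings of $F$ in $U$, and let $F^*$ be the union of the sets $F_U$. We choose $c_1$ so large that all sets below meet the size requirements of the lemmas applied to them.

Suppose that some $U$ contains no pool string. By $(*)$, we have $|X_\sigma[U]|\leq|X_\sigma|/2^m$. Apply part 1 of Corollary 4 to $U$ and $F_U$, and keep both ribbons. This gives (b).

Otherwise, consider the following zero-sum game for each $U$. One player picks a pool string $z$ in $U$. The other picks an open segment $s\subseteq R$ on a standard line. Let $\delta_U(s)$ be the fraction of $F_U$ that meets $s$. The payoff to the first player is
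$$\mathbf 1[z\text{ meets }s]-\delta_U(s)/c_0 .$$

*Case 1: every game has value at least $-1/m^2$.* Let $\nu_U$ be an optimal strategy of the first player. Let $\nu$ be the mixture of the $\nu_U$ with weights $|F_U|/|F^*|$. Averaging over $U$ gives (P3) for $F^*$ with $K=m^2$. Strings in different regions $U$ are disjoint, and $|F_U|\leq|F|/m^7$. This gives (P1) and (P2), so (a) holds.

*Case 2: some game has value less than $-1/m^2$.* By the minimax theorem, there is a rational distribution $\xi$ on segments such that
$$\xi(z)<\delta/c_0-1/m^2\qquad\text{for every pool string }z\text{ in }U .$$
Here $\delta$ is the average of $\xi(z)$ over $z\in F_U$. In particular, $\delta>1/m^2$.

Apply Lemma 6 to $F_U$ and $\xi$, obtaining $u,v,c,d$. Let $W$ be the test set of the strings of $X_\sigma$ that lie in $U\setminus(u\cup v)$ and meet both $c$ and $d$. By Lemma 6, $W$ contains $|F|/m^{O(1)}$ strings of $F$ and no pool string. By $(*)$, we have $|W|\leq|X_\sigma|/2^m$.

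Since $\sigma$ is valid, the strings of $F\cap W$ contain passages of both its ribbons. Apply Lemma 7 to these strings, the first ribbon and $c$. Apply it again to the strings provided by its part 1, the second ribbon and $d$. A constant fraction of $F\cap W$ remains.

Remove from $U\setminus(u\cup v)$ the four strings that contain the new sides, making them borders. Then apply part 1 of Corollary 4 to the remaining strings. The resulting region and the two new ribbons form a base state $\sigma'$, which is valid by part 2 of Lemma 7. The set $X_{\sigma'}$ contains $|F|/m^{O(1)}$ strings of $F$.

Every string in $X_{\sigma'}$ contains passages of both new ribbons. By part 3 of Lemma 7, it meets $c$ and $d$ and contains passages of both old ribbons. Those passages are exposed, so the string belongs to $X_\sigma$. Hence $X_{\sigma'}\subseteq W$, and (b) holds. ∎

**Lemma 9.** *There is a constant $C$ with the following property. If $\sigma$ is a valid base state with $|X_\sigma|<2^{jm}$, and $F\subseteq X_\sigma$ is a set of disjoint strings, then $\mathrm{val}(X_\sigma)\geq|F|/m^{Cj}$.*

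*Proof.* We use induction on $j$. For $j=0$ the set $X_\sigma$ is empty.

For $j\geq1$, build a binary tree of pairs $(R,F_R)$. Its root consists of the region of $\sigma$ and the set $F$. A pair is a leaf if $|F_R|<m^{c_1}$ or if alternative (b) of Lemma 8 holds for it.

Otherwise, alternative (a) holds. We split $R$ by Lemma 3, using $K=m^2$, the set $F^*$ and its proxy. Each child receives the strings of $F^*$ that it contains. At even depths we use the first option, with $Y$ the set of pool strings in $R$. At odd depths we use the second option, with $Y=\emptyset$.

Over two levels, the number of borders changes from $k$ to at most $2k/3+O(m)$. So it never exceeds $k_1m$ when $k_1$ is large enough. All sites and definers are among those allowed in Step 3. Hence every set $X_\sigma[R]$ in the tree belongs to $\mathcal X$. Sibling regions are disjoint, so $\mathrm{val}(X_\sigma)$ is at least the sum of $\mathrm{val}(X_\sigma[R])$ over the leaves.

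Every two levels reduce the number of pool strings in a region by a factor of at least $4/3$. Alternative (a) cannot hold in a region without pool strings. The tree therefore has depth $O(m)$. Each level loses an $O(\log m/m)$ fraction of the strings, so the leaves together retain at least
$$\bigl(1-O(\log m/m)\bigr)^{O(m)}\,|F|\;\geq\;|F|/m^{c_2}$$
strings, for some constant $c_2$.

At a leaf with $|F_R|<m^{c_1}$, a single string gives $\mathrm{val}(X_\sigma[R])\geq|F_R|/m^{c_1}$. At any other leaf, induction applied to $\sigma'$ gives
$$\mathrm{val}(X_\sigma[R])\geq|F_R|/m^{c_1+C(j-1)} .$$
Summing over the leaves proves the lemma with $C=c_1+c_2$. ∎

*Proof of Theorem 1.* There are fewer than $2^{(m+1)m}$ strings. Apply Lemma 9 with $j=m+1$ to an optimal solution and to the base state consisting of the whole interior of the frame and two empty ribbons. The approximation ratio is $m^{O(m)}=2^{O(\sqrt{\log n}\log\log n)}$. This absorbs the factor $O(\log n)$ lost on the weights. ∎

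## 6 Applications

The reductions below are standard. The last two combine several input objects into one, and the third creates objects of unbounded complexity even when the input consists of line segments.

**Theorem 10.** *Let $G$ be the intersection graph of a given set of objects with $n$ vertices in total. Each of the following problems has a randomized polynomial-time $2^{O(\sqrt{\log n}\log\log n)}$-approximation:*

1. *coloring $G$ with the minimum number of colors;*
2. *for a fixed connected graph $H$, packing the maximum number of disjoint, pairwise non-adjacent induced copies of $H$;*
3. *given node weights and an even integer $d\geq2$, finding a heaviest set of nodes at pairwise distance at least $d$.*

*Proof.* Let $\beta$ be the ratio in Theorem 1.

**(1)** Repeatedly compute an independent set among the uncolored nodes and give it a new color. Running the algorithm several times per round makes the failure probability negligible. Each round colors at least a $1/(\beta\chi(G))$ fraction of the uncolored nodes. So $O(\beta\chi(G)\log n)$ colors suffice.

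**(2)** For every induced copy of $H$, take the union of its objects. These unions are connected, and there are polynomially many of them. Two unions are disjoint exactly when the two copies are disjoint and non-adjacent. Apply Theorem 1 to the unions.

**(3)** Replace each object by the union of all objects within distance $(d-2)/2$ of it in $G$, keeping its weight. Two such unions are disjoint exactly when the corresponding nodes have distance at least $d$. Apply Theorem 1 to the unions. ∎

## 7 Concluding Remarks

We have shown that the separators behind the quasi-polynomial-time scheme for arbitrary planar objects can be described compactly enough to give a subpolynomial ratio in polynomial time. Several questions remain open.

- **A smaller ratio.** Theorem 1 does not give a polylogarithmic or constant ratio. Each restart keeps one pair of ribbons and loses a factor $m^{O(1)}$. Improving on $\sqrt{\log n}$ by this method seems to require keeping many ribbons at once without letting their number grow.
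- **Removing the representation.** Both the running time and the ratio depend on the size of the given representation, which can be exponential in the number of nodes. Can a ratio subpolynomial in the number of nodes be achieved from the graph alone? Does it extend to the graph classes of Bonnet and Chang [5]?
- **Derandomization.** Randomness is used only to obtain $(*)$. The family of test sets has quasi-polynomial size, so the greedy hitting-set algorithm does not apply directly.

## References

1. A. Adamaszek, S. Har-Peled and A. Wiese. Approximation schemes for independent set and sparse subsets of polygons. *J. ACM* 66(4):29, 2019.
2. P. K. Agarwal and N. H. Mustafa. Independent set of intersection graphs of convex objects in 2D. *Comput. Geom.* 34:83–95, 2006.
3. M. de Berg, H. L. Bodlaender, S. Kisfaludi-Bak, D. Marx and T. C. van der Zanden. A framework for Exponential-Time-Hypothesis-tight algorithms and lower bounds in geometric intersection graphs. *SIAM J. Comput.* 49:1291–1331, 2020.
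4. M. de Berg, S. Kisfaludi-Bak, M. Monemizadeh and L. Theocharous. Clique-based separators for geometric intersection graphs. arXiv:2109.09874, 2021.
5. É. Bonnet and Y. Chang. QPTAS for Max Weight Independent Set in graphs with strongly edge-sublinear separators. arXiv:2610.16025, 2026.
6. T. M. Chan and S. Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. *Discrete Comput. Geom.* 48:373–392, 2012.
7. J. Chuzhoy and A. Ene. On approximating maximum independent set of rectangles. *Proc. FOCS*, 2016. arXiv:1608.00271.
8. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4:387–421, 1989.
9. J. Fox and J. Pach. Computing the independence number of intersection graphs. *Proc. SODA*, 2011.
10. W. Gálvez, A. Khan, M. Mari, T. Mömke, M. Reddy and A. Wiese. A $(2+\varepsilon)$-approximation algorithm for maximum independent set of rectangles. arXiv:2106.00623, 2021.
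11. R. J. Lipton and R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.* 36:177–189, 1979.
12. D. Marx and M. Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. *Proc. ESA*, 2015.
13. J. S. B. Mitchell. Approximating maximum independent set for rectangles in the plane. *Proc. FOCS*, 2021. arXiv:2101.00326.
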